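\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\sH}{\mathsf H}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Invertibility on general graphs]{Sharp transition of invertibility for random matrices supported on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52, 05C80.}
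\keywords{Random matrices, sparse matrices, invertibility, percolation, transitive graphs, perfect matchings}

\begin{abstract}
Keep each edge of a $d$-regular bipartite or directed graph independently with probability $p\le 1/2$, and let $A_n$ be the resulting $n\times n$ adjacency matrix. For the complete graph, $A_n$ becomes invertible as soon as its zero rows and columns disappear. We prove that the same happens, including in the critical window and at the hitting time, on every transitive graph with $d/\log n\to\infty$, and on every regular graph of such degree that has no non-trivial small edge cut. We also show that a matrix with independent entries of arbitrary laws is singular with probability at most $e^{-cK}$ if its randomness dominates $K\ge C\log n$ times a well connected doubly stochastic profile. This extends the exponential bound of Kahn, Koml\'os and Szemer\'edi to all transitive patterns of logarithmic degree. Both results come from a comparison principle that needs no assumption besides independence: the rank of a random matrix stochastically dominates the matching number of an explicit random graph.
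\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\sH$ be a simple $d$-regular bipartite graph with $n$ vertices in each part. We identify its vertices with the rows and columns of an $n\times n$ matrix, which we call \emph{lines}, and its edges with positions in the matrix. A regular directed graph on $n$ vertices, with loops allowed, defines such an $\sH$ through its adjacency matrix. Let $A_n=A_n(\sH,p)$ have independent $\Ber(p)$ entries on the edges of $\sH$ and zeros elsewhere, and put
\[
\Omega_0:=\{\text{some line of $A_n$ is zero}\}.
\]
On $\Omega_0$ the matrix is singular. Our first result says that this is the only relevant obstruction for two wide classes of graphs.

\begin{dfn}\label{def:robust}
The graph $\sH$ is \emph{transitive} if the automorphisms preserving its two parts act transitively on each part. For an integer $L\ge1$, it is \emph{$L$-robust} if at least $Ld$ edges leave $U$ whenever $U$ is a subset of a connected component $V$ with $2L\le |U|\le |V|-2L$.
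\end{dfn}

\begin{thm}\label{thm:sharp}
There is an absolute constant $L$ with the following property. Let $\sH=\sH_n$ be transitive or $L$-robust, and suppose that $d/\log n\to\infty$.
\begin{enumerate}
\item[(i)] For any $p=p_n\in(0,1/2]$,
\[
\P\big(\{A_n\text{ is singular}\}\cap\Omega_0^c\big)\to0 .
\]
\item[(ii)] Start from the zero matrix and insert ones at the edges of $\sH$ in a uniformly random order. With probability tending to one, the first matrix without a zero line is invertible.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:window}
In the setting of Theorem \ref{thm:sharp}(i), if $n(1-p)^d\to\lambda\in[0,\infty]$, then
\[
\P(A_n\text{ is invertible})\to e^{-2\lambda}.
\]
In particular, for fixed $\vep>0$ the limit is $1$ if $pd\ge(1+\vep)\log n$, and $0$ if $pd\le(1-\vep)\log n$.
\end{cor}

The transitive case contains the Cayley digraphs of all finite groups, and hence periodic band matrices in every dimension. Robustness is a weak expansion requirement. For example, it follows from $d-\lambda_2(\sH)\ge 2L$, where $\lambda_2$ is the second largest eigenvalue (use \eqref{eq:small-sets} below when the smaller side has at most $d$ lines).

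\begin{rmk}\label{rmk:needed}
Neither hypothesis of Theorem \ref{thm:sharp} can be dropped. The following example is in the spirit of \cite{GKK,GLS}. Join rows $u_1,\dots,u_d$ to $d-1$ common columns, and columns $v_1,\dots,v_d$ to $d-1$ common rows. For each $i$ take a new copy of $K_{d,d}$, delete one edge from a row $x_i$ to a column $y_i$, and add $u_iy_i$ and $x_iv_i$. This graph is $d$-regular with $n\sim d^2$. Every perfect matching contains both $u_iy_i$ and $x_iv_i$ for some $i$, so $A_n$ is invertible with probability at most $dp^2$.

As for the degree, take $n/d$ disjoint copies of $K_{d,d}$, with $2^d\asymp n\sqrt d$ and $p=1/2$. With probability tending to one there is no zero line, but two rows are equal.
\end{rmk}

For the complete graph the problem has a long history. Koml\'os \cite{K} proved that a dense Bernoulli matrix is invertible with probability tending to one. An exponential bound on the singularity probability is due to Kahn, Koml\'os and Szemer\'edi \cite{KKS}, the correct exponent to Tikhomirov \cite{T}, and the exact asymptotics for signs to Hu, Song and Wu \cite{HSW}. In the sparse regime, Costello and Vu \cite{CV} found the threshold for Erd\H{o}s--R\'enyi graphs, and Addario-Berry and Eslava \cite{AE} proved the hitting time theorem. Basak and Rudelson \cite{BR}, whose paper is our starting point, gave a quantitative form of the transition in which the smallest singular value is bounded below on $\Omega_0^c$. The singularity probability above the threshold was then determined in \cite{LT,H,JSS}, and the rank below it in \cite{GKSS}. In all of these works every row is spread over all the columns.

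Less is known when the zero pattern is prescribed. The estimates of Rudelson and Zeitouni \cite{RZ} and of Cook \cite{C} concern profiles with order $n^2$ random entries. Tikhomirov \cite{T2} treats arbitrary profiles, but for a shifted matrix whose entries have bounded densities. The circular law was recently proved for narrow band matrices \cite{Han} and for doubly stochastic profiles \cite{HS}, but a limit law does not detect a single eigenvalue at the origin. We know of no earlier theorem that locates the invertibility threshold of a discrete matrix on general sparse patterns, even up to a constant factor.

Our second result allows all densities and all entry laws. For a complex random variable $a$ with an independent copy $a'$, let
\[
q(a):=\P(a\ne a').
\]
We regard a doubly stochastic matrix $S$ as a weighted bipartite graph. We call it \emph{$\kappa$-connected} if every edge cut of every connected component has weight at least $\kappa$.

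\begin{thm}\label{thm:exp}
There are absolute constants $c,C>0$ with the following property. Let $S$ be an $n\times n$ doubly stochastic $\kappa$-connected matrix, where $0<\kappa\le1$, and let $K\ge C\kappa^{-1}\log (2n)$. If $A=(a_{ij})$ has independent complex entries with $q(a_{ij})\ge KS_{ij}$ for all $i,j$, then
\[
\P(A\text{ is singular})\le e^{-cK}.
\]
\end{thm}

There are no moment or density assumptions, and an arbitrary deterministic matrix may be added to $A$.

\begin{cor}\label{cor:exp}
Let $\sH$ be transitive or $L$-robust. Let $A$ have independent entries, with $q(a_{ij})\ge q$ on the edges of $\sH$. If $qd\ge C\log(2n)$, then $\P(A\text{ is singular})\le e^{-cqd}$, where $c,C>0$ are absolute constants.
\end{cor}

Thus random signs on any transitive pattern of degree $d\ge C\log n$ give a singular matrix with probability at most $e^{-cd}$. For $A_n(\sH,p)$ with $p\le1/2$ the exponent has the right order, since a given row vanishes with probability $(1-p)^d$.

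The principle behind both theorems holds for every matrix with independent entries.

\begin{thm}\label{thm:comparison}
Let $A=(a_{ij})$ be an $n\times n$ matrix with independent complex entries, and let $0<\tau<1$. Mark each line independently with probability $\tau$. Form a bipartite graph $\mathsf G$ by including, independently, each position $(i,j)$ that lies in at least one unmarked line with probability $c\tau^4q(a_{ij})$, where $c>0$ is an absolute constant. Then for every $r$,
\[
\P(\rank A<r)\le\P(\mathsf G\text{ has no matching of size }r).
\]
Moreover, $\P(\per A=0)\le \P(\mathsf G\text{ has no perfect matching})$.
\end{thm}

When all $q(a_{ij})$ are bounded below, Hall's theorem shows that the last probability is exponentially small for small $\tau$. This recovers the bound of \cite{KKS}, with an unspecified constant, and its analogue for permanents due to Hunter, Kwan and Sauermann \cite{HKS}.

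\begin{rmk}
Our results concern exact invertibility, and we do not estimate the smallest singular value. The method uses linearity of the determinant in each line. It therefore covers undirected graphs only when they are bipartite. Theorem \ref{thm:sharp} also leaves open graphs with $d\asymp\log n$, such as the hypercube.
\end{rmk}

Section \ref{sec:outline} describes the strategy. Section \ref{sec:comparison} proves Theorem \ref{thm:comparison}, and Section \ref{sec:away} proves Theorem \ref{thm:exp} and Corollary \ref{cor:exp}. Section \ref{sec:near} treats the regime $pd\asymp\log n$, and Section \ref{sec:proofs} deduces Theorem \ref{thm:sharp} and Corollary \ref{cor:window}. Two structural lemmas are proved in the appendices.

\section{Proof outline}\label{sec:outline}

Instead of studying possible kernel vectors, we change the matrix one line at a time, in a way that can only increase the singularity probability. The aim is to insert \emph{indeterminates} at many positions. If these positions contain a perfect matching, the determinant cannot vanish.

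A row is treated as follows. With probability $1-\tau$ we keep it and add indeterminates at a small random fraction of its random entries. With probability $\tau$ we \emph{mark} it and replace it by a sparser symmetrized copy. The sparser copy lies in a subspace more often than the original row does, and this gain pays exactly for the indeterminates. Comparison with a sparser sum goes back to Hal\'asz \cite{Hal} and \cite{KKS}, and it is used recursively in \cite{HKS}. The new point is that our two alternatives have total mass one. Nothing is lost in a step, so the step can be applied to all $n$ rows and then to all $n$ columns.

After these two sweeps, only the positions with a marked row and a marked column cannot hold an indeterminate. Each line has few such positions, so a crude lower bound on the rank of this block suffices. A K\"onig-type theorem turns singularity into the existence of a bad edge cut, and we sum over cuts using Karger's bound. Cut counting was used for perfect matchings in \cite{GKK}. This proves Theorem \ref{thm:exp}.

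Near the threshold a line receives only a small multiple of $\log n$ indeterminates on average. This causes three difficulties.
\begin{itemize}
\item Some lines have very few ones. We eliminate them by pivoting on private neighbours, much as low degree vertices are handled in \cite{CV,BR}.
\item A sparser copy of a line may be zero. We prevent this by using the random \emph{locations} of a prescribed number of ones.
\item There are too many cuts. We modify each cut so that no line has nearly all its edges across it. Such cuts are few, as we show by a random contraction in the manner of Ghaffari, Nowicki and Thorup \cite{GNT}.
\end{itemize}

The letters $c,C$ denote positive constants that may change from line to line, and ``whp'' means with probability tending to one. Besides the usual Chernoff bounds, we use that a sum $\Sigma$ of independent $[0,1]$-valued variables satisfies
\begin{equation}\label{eq:chernoff}
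\P(\Sigma\ge s)\le (e\,\E\Sigma/s)^s,\qquad s>0.
\end{equation}

\section{Comparison with indeterminate entries}\label{sec:comparison}

\subsection{A relative anti-concentration inequality}

\begin{lem}\label{lem:halasz}
There is an absolute constant $c_0\in(0,1/8)$ with the following property. Let $0<\tau<1$, $\mu:=c_0\tau^2$ and $0\le\delta<1$. Let $\xi_1,\dots,\xi_N$ be independent real random variables with characteristic functions $\varphi_j$, and put
\[
f(x):=\sum_j\big(1-|\varphi_j(x)|^2\big),\qquad Q:=\sum_j q(\xi_j),\qquad \Xi:=\Big\{x:\prod_j|\varphi_j(x)|>\delta\Big\}.
\]
Let $\zeta$ be a real random variable whose characteristic function $\psi$ is non-negative and satisfies
\begin{equation}\label{eq:psi}
\psi(x+y)\ge e^{-\mu f(x+y)}\qquad\text{whenever } x\in\Xi\text{ and } f(y)\le1/\mu .
\end{equation}
Then for every $m\in\R$,
\[
\big(\tau+\min(1,\mu Q)\big)\,\P\Big(\sum_j\xi_j=m\Big)\le\tau\,\P(\zeta=0)+2\delta .
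\]
\end{lem}

\begin{proof}
Let $\Av$ denote the average over $[-R,R]$, and let $R\to\infty$. The average of a characteristic function tends to the mass at zero. Hence $\Av f\to Q$ and $\Av\psi\to b:=\P(\zeta=0)$. Since $\prod_j|\varphi_j|\le e^{-f/2}$, we also have
\[
\P\Big(\sum_j\xi_j=m\Big)\le a+\delta,\qquad\text{where } a:=\limsup_{R\to\infty}\Av\big(e^{-f/2}\mathbf 1_\Xi\big).
\]
It suffices to prove that $(\tau+\min(1,\mu Q))a\le\tau b$. The identity
\[
f(x)=\tfrac12\sum_j\E\big|e^{ix(\xi_j-\xi_j')}-1\big|^2
\]
shows that $\sqrt f$ is even, continuous and subadditive, and that $f\le2Q$.

Suppose first that $Q\ge80^2$. Put $\rho:=\min(Q,1/\mu)^{1/2}$, so that $\rho\ge80$ if $c_0$ is small. As $\sup f\ge Q$, for every integer $0\le l<\rho$ there is $y_l$ with $f(y_l)=l^2$. For any $x$,
\[
f(x-y_l)\ge\big(\sqrt{f(x)}-l\big)^2\qquad\text{and}\qquad \mu f(x)\le 2+\tfrac14\big(\sqrt{f(x)}-l\big)^2 .
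\]
It follows that
\[
\sum_l e^{-f(x-y_l)/2}\mathbf 1_\Xi(x-y_l)\le e^{2-\mu f(x)}\sum_{l}e^{-(\sqrt{f(x)}-l)^2/4}\le40\,e^{-\mu f(x)} .
\]
If the left side is non-zero, then \eqref{eq:psi} gives $e^{-\mu f(x)}\le\psi(x)$. So the left side is always at most $40\psi(x)$, and averaging gives $\rho a\le40b$. Therefore $\tau a\le\tau b/2$, and
\[
\min(1,\mu Q)\,a=\mu\rho^2a\le40\sqrt\mu\, b\le\tau b/2 .
\]

Now suppose that $Q<80^2$. For small $c_0$ we have $f\le2\cdot80^2\le1/\mu$. Since $0\in\Xi$, condition \eqref{eq:psi} gives $\psi\ge e^{-\mu f}\ge e^{-f/2}+c_1f$ everywhere, with an absolute constant $c_1>0$. Hence $b\ge a+c_1Q$. If $c_0\le c_1$, then $\mu Qa\le\tau c_1Q\le\tau(b-a)$, as required.
\end{proof}

\subsection{Sweeping the rows}

For a set $G$ of positions, let $T_G$ be the matrix with distinct indeterminates on $G$ and zeros elsewhere. In a matrix $A+T_G$ we call $A$ the \emph{numerical part}. Ranks are taken over the field of rational functions.

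The \emph{$\mu$-thinning} of a random variable $a$ is $\beta(a-a')$, where $\beta$ is an independent $\Ber(\mu/4)$ variable. It is non-zero with probability $\mu q(a)/4\le 1/2$, and its value of $q$ is at least $\mu q(a)/4$. Consequently, if $\tilde a$ is obtained from $a$ by a $\mu_1$-thinning followed by a $\mu_2$-thinning, then
\begin{equation}\label{eq:atoms}
\sup_x\P(\tilde a=x)\le1-\nu q(a),\qquad\text{where }\nu:=\mu_1\mu_2/16 .
\end{equation}

The next proposition is used with $h=0$ everywhere except in Section \ref{sec:near}.

\begin{prop}[One sweep]\label{prop:sweep}
Let $0<\tau<1$ and $\mu=c_0\tau^2$. Assume either that $h=k=\delta=0$, or that for some $\eta\in(0,1)$ the integers $h,k\ge0$ and the number $\delta$ satisfy
\[
\mu h\ge36\eta^{-2},\qquad k\le\eta\mu h/2,\qquad\delta=\eta^{h/2}.
\]
Let $G$ be a fixed set of positions. Suppose that the $i$-th row of $A$ is
\[
m_i+\sum_{j=1}^na_{ij}e_j+\sum_{l=1}^he_{J_{il}},
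\]
where $m_i\in\C^n$ is deterministic and all the variables $a_{ij}\in\C$, $J_{il}\in[n]$ are independent. Let $R_i$ be independent random sets of positions in row $i$, independent of $A$, with $\P((i,j)\in R_i)\le\mu q(a_{ij})$.

Mark each row independently with probability $\tau$. If row $i$ is unmarked, add $R_i$ to $G$. If it is marked, replace its numerical part by
\begin{equation}\label{eq:lazy}
\sum_{j=1}^n\tilde a_{ij}e_j+\sum_{s=1}^k\big(e_{J_s}-e_{J_s'}\big),
\end{equation}
in which all summands are independent. Here $\tilde a_{ij}$ is a $\mu$-thinning of $a_{ij}$. Each pair $(J_s,J_s')$ is produced by choosing $l\in[h]$ uniformly and taking two independent copies of $J_{il}$. Call the result $A'+T_{G'}$. Then for every $r$,
\[
\P\big(\rank(A+T_G)<r\big)\le\P\big(\rank(A'+T_{G'})<r\big)+2n\delta .
\]
The same inequality holds for the event that the permanent is the zero polynomial. Both remain true if we set to zero any collection of the $\tilde a_{ij}$ that is determined by the marks and the sets $R_i$.
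\end{prop}

\begin{proof}
We modify the rows one at a time. Fix $i$ and condition on the present state of all other rows. Then the event in question either is impossible or has the following form, for a subspace $W\subset\C^n$: the numerical part of row $i$ lies in $W$, and $e_j\in W$ for each position $(i,j)$ holding an indeterminate. We may assume that the second condition holds for the positions in $G$. Let $P_0$ and $P_1$ be the probabilities that the original row and the row \eqref{eq:lazy} lie in $W$. Let $\pi$ be the probability that $R_i$ contains some $(i,j)$ with $e_j\notin W$. The modification changes the probability of the event from $P_0$ to
\[
(1-\tau)(1-\pi)P_0+\tau P_1\ \ge\ P_0-(\tau+\pi)P_0+\tau P_1 .
\]
So it is enough to show that $(\tau+\pi)P_0\le\tau P_1+2\delta$.

Choose a real-linear functional $\Lambda$ on $\C^n/W$ from an absolutely continuous law. A fixed non-zero vector is almost surely not annihilated by $\Lambda$. By Fubini's theorem we may fix $\Lambda$ so that the original row, the row \eqref{eq:lazy} and each $(a_{ij}-a_{ij}')e_j$ almost surely lie in $W$ whenever $\Lambda$ vanishes on them. We apply Lemma \ref{lem:halasz} to the variables $\Lambda(a_{ij}e_j)$ and $\Lambda(e_{J_{il}})$, and we take for $\zeta$ the value of $\Lambda$ on \eqref{eq:lazy}. Then $Q\ge\sum_{j:e_j\notin W}q(a_{ij})$, so $\pi\le\min(1,\mu Q)$. It remains to check \eqref{eq:psi}.

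Write $f=f_1+f_2$ according to the two kinds of variables. The first sum in \eqref{eq:lazy} contributes to $\psi$ the factor
\[
\prod_j\Big(1-\frac\mu4\big(1-|\varphi_j|^2\big)\Big)\ge e^{-\mu f_1}.
\]
This settles the case $h=0$. For $h>0$ the second sum contributes $F^k$, where $F:=1-f_2/h\in[0,1]$. Let $x\in\Xi$ and $f(y)\le1/\mu$. By the inequality of arithmetic and geometric means, $F(x)^{h/2}>\delta$, that is, $F(x)>\eta$. Since $\sqrt{f_2}$ is subadditive,
\[
F(x+y)\ge\eta-3(\mu h)^{-1/2}\ge\eta/2 .
\]
At the point $x+y$ we therefore have $F^k\ge\exp(-2k(1-F)/\eta)\ge e^{-\mu f_2}$. This proves \eqref{eq:psi}.

For the last assertion, condition on the marks, the sets $R_i$ and all but one of the rows, and choose $\Lambda$ in the same way. Deleting some $\tilde a_{ij}$ from a marked row removes factors lying in $[0,1]$ from the non-negative function $\psi$. This cannot decrease $P_1=\lim\Av\psi$.
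\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Put $\mu=c_0\tau^2$ and $\nu=\mu^2/16$. For each line $v$, let $R_v$ contain each position $e$ of $v$ independently with probability $\nu q(a_e)$. Apply Proposition \ref{prop:sweep} to the rows, with $h=0$ and $G=\varnothing$. Given the row marks and the sets $R_v$ of the rows, the numerical entries are independent, and the entry at $e$ has $q\ge\mu q(a_e)/4$. So we may apply the proposition again, now to the columns.

Given all the marks, each position $e$ with an unmarked end now holds an indeterminate with probability at least $\nu q(a_e)$, independently of the others. A matching of $r$ such positions gives a monomial with coefficient $\pm1$ in an $r\times r$ minor. For $r=n$ it also gives one in the permanent. The theorem follows with $c=c_0^2/16$.
\end{proof}

\section{Invertibility away from the threshold}\label{sec:away}

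Let $S$ be doubly stochastic. The \emph{weight} of a set of positions is the sum of the corresponding entries of $S$. For a set $U$ of lines, let $\partial U$ be the set of edges with exactly one end in $U$. Let $\partial^+U$ be the set of edges whose row is in $U$ and whose column is not. Denote their weights by $w(U)$ and $w^+(U)$. Let $\Delta(U)$ be the number of rows in $U$ minus the number of columns in $U$. Since every line has weight one,
\begin{equation}\label{eq:balance}
\Delta(U)=2w^+(U)-w(U)\le w(U).
\end{equation}

We use two known results.

\begin{fact}[{\cite[Section 8]{KS}}]\label{fact:karger}
Suppose that every cut of a weighted graph on $N$ vertices has weight at least $\kappa>0$. Then for every integer $j\ge1$, at most $N^{2j}$ cuts have weight at most $j\kappa$.
\end{fact}

\begin{fact}[{K\"onig's theorem for mixed matrices, \cite[Section 4.2]{M}}]\label{fact:murota}
Let $X$ be a complex $n\times n$ matrix. If $X+T_G$ is singular, then there are a set $I$ of rows and a set $J$ of columns such that
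\[
G\cap(I\times J)=\varnothing\qquad\text{and}\qquad\rank X_{I,J}<|I|+|J|-n .
\]
\end{fact}

If $X+T_G$ is block diagonal with square blocks, we apply Fact \ref{fact:murota} to a singular block. We also use a \emph{scaling principle}: if $A+T_G$ is singular, it stays singular when lines of $A$ are multiplied by non-zero scalars, and when we pass to a limit of such numerical parts. Indeed, the scalars can be absorbed into the indeterminates, and the coefficients of $\det(A+T_G)$ are continuous in $A$.

\begin{lem}\label{lem:rank}
Let $X$ be a rectangular matrix with independent entries such that $\sup_x\P(X_e=x)\le1-\pi_e$, where $\pi_e\ge0$. Suppose that $\sum_e\pi_e\ge\Pi$, and that the sum of $\pi_e$ over each line is at most $\lambda$. Then for $\rho>0$,
\[
\P(\rank X<\rho)\le\exp\big(\rho-(\Pi-2\rho\lambda)/2\big).
\]
\end{lem}

\begin{proof}
We grow an invertible submatrix, starting from the empty one and keeping its rows and columns fully exposed. As long as possible, pick an unexposed entry $e$ outside these lines and expose it. The minor enlarged by the row and the column of $e$ is an affine function of $X_e$ with non-zero slope. So it is non-zero with conditional probability at least $\pi_e$. In that case we record a success, enlarge the submatrix, and expose the two new lines.

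If $N$ counts the successes and $\Pi'$ is the sum of $\pi_e$ over the entries picked so far, then $\exp(-N+\Pi'/2)$ is a supermartingale. If $\rank X<\rho$, the process ends with $N<\rho$ and $\Pi'\ge\Pi-2\rho\lambda$. Markov's inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Perform the two sweeps from the proof of Theorem \ref{thm:comparison}, with $\tau=1/100$. By the scaling principle we may then delete the numerical entries in all unmarked lines. It remains to bound the probability that $X+T_G$ is singular, where $X$ consists of twice thinned entries at the positions with both ends marked.

Since $S_e\le1/K$, Chernoff's bound shows that outside an event of probability $2ne^{-\tau K/3}$, the edges from any line to marked lines have weight at most $2\tau$. Fix such marks. We may assume that $X$ and $G$ vanish outside the support of $S$, by conditioning at the outset on the entries of $A$ there.

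Each component of $S$ has equally many rows and columns. If $X+T_G$ is singular, take $I,J$ from Fact \ref{fact:murota} inside one component. Let $U$ consist of $I$ and the columns of this component outside $J$, and put $w=w(U)$. Then
\begin{equation}\label{eq:certificate}
G\cap\partial^+U=\varnothing,\qquad\rank X_{I,J}<\Delta(U)\le w .
\end{equation}
In particular $\Delta(U)\ge1$, so $w\ge1$ and $w^+(U)\ge w/2$ by \eqref{eq:balance}.

Fix a set $U$ with $\Delta(U)\ge1$. If the edges of $\partial^+U$ with an unmarked end have weight at least $w/4$, then $G$ misses them with probability at most $e^{-\nu Kw/4}$. Otherwise the edges with both ends marked have weight at least $w/4$. By \eqref{eq:atoms}, Lemma \ref{lem:rank} then applies with $\Pi=\nu Kw/4$, $\lambda=2\tau\nu K$ and $\rho=w$. In both cases \eqref{eq:certificate} has probability at most $e^{-\nu Kw/20}$, provided $C$ is large.

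By Fact \ref{fact:karger}, for each integer $m\ge1$ the components contain altogether at most $(2n)^{8m/\kappa}$ sets $U$ with $m\le w(U)<m+1$. Hence
\[
\P(A\text{ is singular})\le2ne^{-\tau K/3}+\sum_{m\ge1}(2n)^{8m/\kappa}e^{-\nu Km/20}\le e^{-cK}.\qedhere
\]
\end{proof}

For a simple $d$-regular bipartite graph we give each edge the weight $1/d$. A set of $m$ lines spans at most $m^2/4$ edges, so
\begin{equation}\label{eq:small-sets}
w(U)\ge|U|/2\qquad\text{if }|U|\le d .
\end{equation}
Thus an $L$-robust graph with $d\ge2L$ is $\frac12$-connected. The transitive case reduces to the robust one by the following lemma, which is proved in Appendix \ref{app:transitive}.

\begin{lem}\label{lem:transitive}
Fix $L$ and let $d$ be sufficiently large. Every transitive $d$-regular bipartite graph has an $L$-robust regular spanning subgraph of degree at least $d-4L$.
\end{lem}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
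If $C$ is large, so is $d$. By Lemma \ref{lem:transitive}, in both cases $\sH$ has an $L$-robust regular spanning subgraph of degree $d_0\ge d/2$. Apply Theorem \ref{thm:exp} to its normalized adjacency matrix, with $\kappa=1/2$ and $K=qd_0$.
\end{proof}

\section{Invertibility near the threshold}\label{sec:near}

In this section and in Appendix \ref{app:structure}, $\sH_0$ is an $L$-robust regular spanning subgraph of $\sH$. We write $d$ for the degree of $\sH_0$, and assume that $\sH$ has degree at most $d+4L$. Weights and components refer to $\sH_0$. We assume that
\begin{equation}\label{eq:regime}
d/\log n\to\infty,\qquad (1-o(1))\log n\le K:=pd=O(\log n).
\end{equation}
In particular $p\to0$.

Give the edges of $\sH$ independent arrival times, uniform in $[0,1]$. Let $A(t)$ be the $0/1$ matrix of the edges that have arrived by time $t$. Let $t_0$ be the first time at which every line meets an edge of $\sH_0$ that has arrived. Let $t_*$ be either $p$ or $\min(\max(t_0,p),2p)$.

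\begin{prop}\label{prop:near}
If $L$ is a sufficiently large absolute constant, then
\[
\P\big(t_0\le t_*\text{ and }A(t_*)\text{ is singular}\big)\to0 .
\]
\end{prop}

\subsection{Tame sets}

For a set $U$ and a line $v$, let $s_U(v)$ be the weight of the edges of $\partial U$ at $v$. Thus $\sum_vs_U(v)=2w(U)$. Fix $\theta\in(0,1/2)$. A non-empty proper subset $U$ of a component is \emph{tame} if $s_U(v)\le1-\theta$ for all $v$. The next lemma permits a union bound over tame sets. Its requirement on $L$ does not involve $\theta$, so we can choose $\theta$ last.

\begin{lem}\label{lem:tame}
Let $c>0$ and $L\ge20/c$. Then $\sum_{U\text{ tame}}n^{-cw(U)}\to0$.
\end{lem}

\begin{proof}
Both sides of a tame cut have at least $\theta d\ge2L$ lines, so $w(U)\ge L$. Let every line choose $2L$ distinct neighbours uniformly and independently, and contract all chosen edges. Each resulting class has more than $2L$ lines. By robustness, every cut of a contracted component has weight at least $L$. By Fact \ref{fact:karger}, for an integer $m\ge L$ at most $(2n)^{7m/L}$ tame sets with $w(U)<m+1$ are unions of classes.

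On the other hand, a given tame set is a union of classes with probability at least
\[
\prod_v\Big(1-\frac{d}{d-2L}\,s_U(v)\Big)^{2L}\ge e^{-C'w(U)},
\]
where $C'$ depends only on $L$ and $\theta$. Taking expectations, we find at most $(2n)^{7m/L}e^{C'(m+1)}$ tame sets with $m\le w(U)<m+1$. Summing over $m\ge L$ completes the proof.
\end{proof}

\subsection{Removing the exceptional lines}

Put $h:=\lfloor K/150\rfloor$ and $g:=\lfloor1/p\rfloor$. The following lemma is proved in Appendix \ref{app:structure}.

\begin{lem}\label{lem:reduction}
Let $L$ be a large absolute constant and let $\theta$ be fixed. There is a procedure that exposes part of the information about the arrival times, including the value of $t_*$. Whp it either finds that $t_0>t_*$, or produces the following objects.
\begin{itemize}
\item A set $D$ of lines, partitioned into \emph{pairs} that are edges of $\sH_0$.
\item A set of \emph{free} edges of $\sH_0-D$.
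\item For each line outside $D$, a family of $2h$ \emph{groups}, each consisting of at least $g/2$ non-free edges of $\sH_0-D$ at this line. All groups are disjoint.
\end{itemize}
They have the following properties.
\begin{enumerate}
\item[(a)] The matrix $A(t_*)$ is singular if and only if a certain matrix $A^\circ$, indexed by the lines outside $D$, is singular. Given the exposed data, $A^\circ$ is the sum of a deterministic matrix, of $\Ber(t_*)$ entries on the free edges, and of a single one at a uniform position in each group. All these variables are independent.
\item[(b)] Each line outside $D$ meets at least $d/5$ free edges.
\item[(c)] Every tame set $U$ separates at most $w(U)/100$ pairs. If also $w^+(U)\ge0.48\,w(U)$, then the free edges in $\partial^+U$ have weight at least $0.11\,w(U)$.
\end{enumerate}
\end{lem}

For the rest of the section we condition on an outcome in which these objects are produced. We must show that $A^\circ$ is invertible whp, uniformly over such outcomes. Note that $q(\Ber(t_*))\ge p$.

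\subsection{The two sweeps}

Since $h\ge(\log n)/200$, we can choose absolute constants $\eta$ and $\tau_1\le10^{-3}$, and then $\tau_2\le\tau_1$, such that for large $n$
\begin{equation}\label{eq:constants}
\eta^{h/2}\le n^{-3},\qquad(12\tau_1)^h\le n^{-3},\qquad(4\tau_2)^{k_1/2}\le n^{-3}.
\end{equation}
Here $\mu_i:=c_0\tau_i^2$ and $k_i:=\lfloor\eta\mu_ih/2\rfloor$ for $i=1,2$. Put $\nu:=\mu_1\mu_2/16$.

For a line $v\notin D$, let $R_v$ be the union of two independent sets. Its \emph{Bernoulli part} contains each free edge at $v$ independently with probability $\nu p$. The other part is a uniform set of $\lfloor\nu K/5\rfloor$ free edges at $v$. By Lemma \ref{lem:reduction}(b), a free edge lies in $R_v$ with probability at most $2\nu p$. This is admissible in both sweeps.

First apply Proposition \ref{prop:sweep} to the rows, with $\tau_1$ and $k_1$. We use $h$ groups of each row and condition on the positions in all other groups.

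Next, call a group of a column \emph{bad} if its one lies in a marked row, or if more than half of its edges do. The groups of a given column are bad independently, each with probability at most $3\tau_1$. By \eqref{eq:constants}, whp every column has $h$ groups that are not bad. Select such groups. Given the row marks and the set of bad groups, the one in each selected group is uniform over at least $g/4$ positions, all in unmarked rows. Now condition on everything except these positions and the current free entries. Apply Proposition \ref{prop:sweep} to the columns, with $\tau_2$ and $k_2$.

Let $G$ be the union of the sets $R_v$ over the unmarked lines, and let $G_0$ be the union of their Bernoulli parts. Call a marked line \emph{light} if it meets fewer than $\nu K/20$ edges of $G_0$. At a position with both ends marked, the numerical entry is a twice thinned free entry, or zero if the position is not free. Using the last assertion of Proposition \ref{prop:sweep}, we delete those of these entries that lie in a light line. Let $X$ be the matrix formed by the remaining ones.

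Let $Y$ be the set of positions that have exactly one marked end and a non-zero numerical entry. An edge of $Y$ from a light line to an unmarked line $u$ is \emph{private} if $Y$ joins $u$ to no other light line. Let $G^*$ be the union of $G$ and the private edges.

\begin{lem}\label{lem:degenerate}
$\P(A^\circ\text{ is singular})\le\P(X+T_{G^*}\text{ is singular})+o(1)$.
\end{lem}

\begin{proof}
By \eqref{eq:constants}, the errors in the two sweeps are $o(1)$. Suppose that the matrix they produce is singular. In its numerical part, multiply each light line by $1/\epsilon$. Multiply each unmarked line $u$ by $\epsilon x_u$ if it meets a private edge, and by $\epsilon^2$ otherwise. Here the numbers $x_u\ne0$ are arbitrary. As $\epsilon\to0$, the numerical part tends to $X$ plus the private entries, each multiplied by its own $x_u$. By the scaling principle the limit, with $T_G$ added, is singular for all choices of the $x_u$. Hence $X+T_{G^*}$ is singular.
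\end{proof}

For sets $U,Z$ of lines, let $F(U,Z)$ consist of the edges of $\sH_0$ that have both ends in $Z$, together with the edges of $\partial U$ that have an end in $Z$.

\begin{lem}\label{lem:typical}
There is an absolute constant $\alpha>0$ such that, for every $\vep>0$, the following hold whp if $\theta=\theta(\vep)$ is small and $L$ is a large absolute constant.
\begin{enumerate}
\item[(1)] Every line outside $D$ meets at least $\alpha K$ edges of $G^*$.
\item[(2)] If $U,Z$ are subsets of one component and $F(U,Z)$ has weight at most $\theta|Z|$, then
\[
|G^*\cap F(U,Z)|\le\vep K\big(w(U)+|Z|\big).
\]
\item[(3)] Let $U$ be tame with $w^+(U)\ge0.48\,w(U)$. Then either $|G\cap\partial^+U|\ge\nu Kw(U)/40$, or the submatrix of $X$ with rows in $U$ and columns outside $U$ has rank at least $5w(U)$.
\end{enumerate}
\end{lem}

\begin{proof}
Whp every line has at most $2\tau_1d$ marked neighbours in $\sH_0$, because $d/\log n\to\infty$. Unless stated otherwise, we condition on such marks and on the set of bad groups. The sets $R_v$, the thinned entries and the pairs $(J_s,J_s')$ are then independent.

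A marked line has at least $d/10$ free edges to unmarked lines. So the marked lines are light independently, each with probability at most $n^{-\nu/100}$, and independently of $Y$.

Each $J_s$, and each $J_s'$, takes any given value with probability at most $4/(hg)\le C/d$. Hence $G\cup Y$ is covered by at most ten random sets, each of which contains any fixed set $F'$ of edges with probability at most $(Cp)^{|F'|}$. These are formed by the two parts of the sets $R_v$, the supports of the thinned entries, the positions $J_s$, and the positions $J_s'$, with rows and columns taken separately. Consequently, for any fixed set $F$ of edges and any $s>0$,
\begin{equation}\label{eq:spread}
\P\big(|(G\cup Y)\cap F|\ge s\big)\le10\,(Cp|F|/s)^{s/10}.
\end{equation}

\emph{Proof of (1).} Only the light lines need an argument. Generate the $k_i$ pairs of a marked line one after another. A pair has two equal members, or repeats an earlier position, with conditional probability $O(p)=o(1)$. Thus, outside an event of probability $n^{-3}$, at most $k_i/10$ pairs do so. In that case the second sum in \eqref{eq:lazy} has at least $k_i$ non-zero entries. For a column these entries lie in unmarked rows. For a row they are independent of the column marks. Averaging over those marks and using \eqref{eq:constants}, we see that at least $k_1/2$ of them lie in unmarked columns, except with probability $n^{-3}$. So whp every marked line meets at least $k_2/2$ edges of $Y$.

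By \eqref{eq:spread}, whp all degrees in $Y$ are at most $CK$. A marked line then shares a $Y$-neighbour with at most $(CK)^2$ other marked lines. Whp, for every marked line at most $C_1:=\lceil 400/\nu\rceil$ of these are light. Finally, consider two marked lines and condition on the at most $CK$ neighbours of the first. The bound \eqref{eq:spread}, applied to the second line, shows that they have more than $k_2/(4C_1)$ common neighbours with probability at most $10(Cp)^{cK}\le n^{-3}$. Hence whp every light line has at least $k_2/4$ private edges. Since $k_2\ge cK$, this proves (1).

\emph{Proof of (2).} We may assume that $Z\ne\varnothing$, so that $z:=w(U)+|Z|\ge1$. By Fact \ref{fact:karger} with $\kappa=1/2$, at most $n^{Cm}$ choices of $(U,Z)$ have $m\le z<m+1$. For each choice $|F(U,Z)|\le\theta zd$. By \eqref{eq:spread} the claim fails for it with probability at most $10(C\theta/\vep)^{\vep Kz/10}$. The union bound succeeds if $\theta$ is small.

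\emph{Proof of (3).} Fix $U$ and put $w=w(U)$. Suppose first that the free edges of $\partial^+U$ with an unmarked end have weight at least $0.05w$. By Chernoff's bound, the first alternative fails with probability at most $n^{-\nu w/200}$.

Otherwise, by Lemma \ref{lem:reduction}(c), the free edges of $\partial^+U$ with both ends marked have weight at least $0.06w$. By \eqref{eq:chernoff},
\[
\P\Big(\sum_{v\text{ light}}s_U(v)\ge w/100\Big)\le\big(200e\,n^{-\nu/100}\big)^{w/100}.
\]
Outside this event, the edges that also avoid the light lines have weight at least $0.05w$. Condition on $G_0$. By \eqref{eq:atoms}, Lemma \ref{lem:rank} applies with $\Pi=0.05\,\nu Kw$, $\lambda=2\tau_1\nu K$ and $\rho=5w$. It shows that the second alternative fails with probability at most $\exp(5w-0.015\,\nu Kw)$.

In both cases the failure probability is $O(n^{-cw})$, with an absolute constant $c>0$. Lemma \ref{lem:tame} completes the proof.
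\end{proof}

\subsection{Proof of Proposition \ref{prop:near}}

Take $\vep:=\min(\alpha,\nu)/200$ and the corresponding $\theta$. By Lemma \ref{lem:degenerate}, it suffices to show that properties (1)--(3) of Lemma \ref{lem:typical} force $X+T_{G^*}$ to be invertible.

Suppose that it is singular. This matrix is supported on $\sH_0-D$. The pairs are edges of $\sH_0$, so each component has equally many rows and columns outside $D$. Apply Fact \ref{fact:murota} to a singular block, which corresponds to a component $V$. We obtain $I,J\subset V\setminus D$. Let $U_0$ consist of $I$ and the columns of $V\setminus D$ outside $J$. Then
\begin{equation}\label{eq:cert2}
G^*\cap(I\times J)=\varnothing,\qquad\rank X_{I,J}<\Delta(U_0).
\end{equation}

Choose $U\subset V$ minimizing
\[
w(U)+(1-2\theta)\,\big|(U\triangle U_0)\setminus D\big| .
\]
Put $Z:=(U\triangle U_0)\setminus D$, $F:=F(U,Z)$, $w:=w(U)$ and $z:=w+|Z|$.

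Moving one line $v$ to the other side changes $w(U)$ by $1-2s_U(v)$. Minimality therefore gives $s_U(v)\le1-\theta$. So either $U$ is tame, or $U\in\{\varnothing,V\}$. Moving all of $Z$ removes the second term, and changes $w(U)$ by $|Z|$ minus twice the weight of $F$. Minimality now shows that $F$ has weight at most $\theta|Z|$. By property (2),
\begin{equation}\label{eq:few}
|G^*\cap F|\le\vep Kz .
\end{equation}

Split $Z$ into $Z_1:=Z\cap(I\cup J)$ and $Z_2:=Z\setminus Z_1$. By \eqref{eq:cert2}, no edge of $G^*$ at a line of $I\cup J$ belongs to $\partial U_0$. Hence every edge of $G^*$ at a line of $Z_1$ belongs to $F$. Property (1) and \eqref{eq:few} give $\alpha K|Z_1|\le2\vep Kz$, so $|Z_1|\le z/100$.

A pair that is not separated by $U$ contributes nothing to $\Delta(U)$. By Lemma \ref{lem:reduction}(c),
\begin{equation}\label{eq:delta}
1\le\Delta(U_0)=\Delta(U\setminus D)+|Z_1|-|Z_2|\le\Delta(U)+\frac{w}{100}+\frac z{100}-|Z_2| .
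\end{equation}
This also holds for $U\in\{\varnothing,V\}$, since then no pair is separated. As $\Delta(U)\le w$, we get $z\le2.01w+z/50$, and so $z\le3w$. If $w=0$, then \eqref{eq:delta} gives $1\le0$. Thus $U$ is tame. Moreover, \eqref{eq:delta} and \eqref{eq:balance} give
\[
w^+(U)\ge0.48\,w\qquad\text{and}\qquad\Delta(U_0)\le2w .
\]

Outside $D\cup Z$, the rows of $U$ lie in $I$ and the columns of $V\setminus U$ lie in $J$. By \eqref{eq:cert2}, every edge of $G\cap\partial^+U$ therefore meets $Z$, and so lies in $F$. By \eqref{eq:few} there are at most $3\vep Kw<\nu Kw/40$ such edges. For the same reason, the submatrix of $X$ with rows in $U$ and columns outside $U$ has rank at most
\[
\rank X_{I,J}+|Z|<2w+3w .
\]
Both alternatives in property (3) fail, which is a contradiction. \qed

\section{Proofs of Theorem \ref{thm:sharp} and Corollary \ref{cor:window}}\label{sec:proofs}

Here $d$ again denotes the degree of $\sH$. Let $N$ be the number of zero lines of $A_n$, and put $\lambda_n:=n(1-p)^d$. Any $r$ lines meet between $rd-r^2$ and $rd$ edges. So if $p\to0$, then for each fixed $r$,
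\begin{equation}\label{eq:moments}
\E\,N(N-1)\cdots(N-r+1)=(1+o(1))(2\lambda_n)^r .
\end{equation}
Note that $p\to0$ whenever $\lambda_n$ is bounded away from zero. In particular, Chebyshev's inequality shows that $\P(\Omega_0)\to1$ if $\lambda_n\to\infty$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $L$ be as in Proposition \ref{prop:near}. Take $\sH_0=\sH$ in the robust case, and take $\sH_0$ from Lemma \ref{lem:transitive} in the transitive case. Fix $\omega=\omega_n\to\infty$ with $\omega\le\log n$ and $\omega(\log n)/d\to0$.

(i) By passing to subsequences, it suffices to treat three regimes. If $pd/\log n\to\infty$, we use Corollary \ref{cor:exp}. If $\lambda_n>\omega$, then $\P(\Omega_0^c)\to0$. In the remaining regime $pd=O(\log n)$ and $\lambda_n\le\omega$, so \eqref{eq:regime} holds.

In that regime, consider the lines that receive no edge of $\sH_0$ by time $p$ but receive an edge of $\sH\setminus\sH_0$ by time $2p$. Their expected number is at most
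\[
2n(1-p)^{d-4L}\cdot8Lp=O(\omega p)=o(1).
\]
So whp the following holds for all $t\in[p,2p]$: the matrix $A(t)$ has no zero line if and only if $t\ge t_0$. Since $A(p)$ has the law of $A_n$, Proposition \ref{prop:near} with $t_*=p$ gives the claim.

(ii) The arrival times order the edges uniformly. Define $p$ by $n(1-p)^d=\omega$. Then \eqref{eq:regime} holds. Whp $A(p)$ has a zero line and $A(2p)$ has none. By the preceding paragraph, whp the last zero line disappears at time $t_0$, and $t_0\in[p,2p]$. Now apply Proposition \ref{prop:near} with the second choice of $t_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:window}]
For $0<\lambda<\infty$, relation \eqref{eq:moments} shows that $N$ converges in law to a Poisson variable with mean $2\lambda$. For $\lambda=0$ we have $\E N\to0$, and the case $\lambda=\infty$ was treated above. Thus $\P(\Omega_0^c)\to e^{-2\lambda}$, and Theorem \ref{thm:sharp}(i) applies.
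\end{proof}

\appendix

\section{Structural properties near the threshold}\label{app:structure}

\begin{proof}[Proof of Lemma \ref{lem:reduction}]
\emph{Step 1: groups and flags.} Divide the edges of $\sH_0$ into three classes, called free edges, row edges and column edges, with two properties.
\begin{itemize}
\item Every line meets at least $d/4$ edges of each class.
\item If $U$ is a subset of a component and $w^+(U)\ge w(U)/3$, then the free edges carry at least a quarter of the weight of $\partial^+U$.
\end{itemize}
A uniformly random division works whp. Indeed, a given $U$ with $w(U)>0$ fails with probability at most $e^{-cdw(U)}$, and we can sum over $U$ using Fact \ref{fact:karger} with $\kappa=1/2$, because $d/\log n\to\infty$. Fix such a division.

At each row choose $\lfloor K/4\rfloor$ disjoint groups of $g$ row edges. At each column choose $\lfloor K/4\rfloor$ disjoint groups of $g$ column edges. A group is \emph{single} if exactly one of its edges arrives by time $2p$, and this edge arrives by time $p$. This has probability $gp(1-2p)^{g-1}\to e^{-2}$.

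A line is \emph{flagged} if fewer than $K/50$ of its groups are single. The flags are independent. A line is \emph{poor} if fewer than $\beta K$ of its edges in $\sH_0$ arrive by time $p$. By Chernoff's bounds and \eqref{eq:regime}, there are absolute constants $\gamma>0$ and $\beta\in(0,1/50)$ such that
\begin{equation}\label{eq:flags}
\P(v\text{ is flagged})\le n^{-\gamma},\qquad\P(v\text{ is poor})\le n^{-1+\gamma/2}.
\end{equation}
For large $n$ these bounds remain true after conditioning on the arrival times of any bounded number of edges.

\emph{Step 2: local structure.} Let $\Gamma$ be the graph of the edges of $\sH$ that arrive by time $2p$, and put $C_0:=\lceil2/\gamma\rceil$. Whp the following hold, with distances measured in $\Gamma$.
\begin{enumerate}
\item[(A1)] At most $C_0$ flagged lines lie within distance $3$ of any line.
\item[(A2)] No poor line lies within distance $3$ of another flagged line.
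\item[(A3)] Any two lines have at most $\beta K/(2C_0)$ common neighbours.
\end{enumerate}
If (A1) fails, then $\Gamma$ has a subtree of bounded size containing $C_0$ flagged lines. By \eqref{eq:flags}, the expected number of these is at most $nK^{O(1)}n^{-\gamma C_0}=o(1)$. The expected number of paths violating (A2) is $O(nK^3\cdot n^{-1+\gamma/2}\cdot n^{-\gamma})=o(1)$. Here we condition on the path and on the possible edge between its ends, after which the two events depend on disjoint sets of edges. Finally, the number of common neighbours of two lines is binomial with mean $O(pK)=o(K)$, so (A3) follows from \eqref{eq:chernoff}.

\emph{Step 3: the pairs.} Expose which groups are single. Then expose all arrival times on the flagged lines. Every unflagged line has an edge of $\sH_0$ by time $p$, so $t_*$ and the event $\{t_0\le t_*\}$ are now determined. Assume that this event occurs.

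Each flagged line $v$ will receive an unflagged \emph{partner} $v'$, joined to $v$ by an edge of $\sH_0$ that arrives by time $t_*$. For a flagged row we require that $v'$ is adjacent in $\Gamma$ to no other flagged row. After choosing these partner columns, we expose all arrival times on them. For a flagged column we require that $v'$ is adjacent in $\Gamma$ to no other flagged column and to no partner column. We then expose all arrival times on the partner rows. Each choice is made by a fixed rule from data already exposed.

The choices are possible when (A1)--(A3) hold. If $v$ is poor, it has a candidate because $t_0\le t_*$, and every candidate works by (A2). Otherwise it has at least $\beta K$ candidates, and by (A1) and (A3) at most $C_0+\beta K/2$ of them are excluded.

Let $D$ be the union of the pairs $\{v,v'\}$. Order its rows as flagged rows followed by partner rows, and its columns as partner columns followed by flagged columns. With matching orders inside these classes, the submatrix of $A(t_*)$ on $D$ has the form
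\[
\begin{pmatrix}I&*\\0&I\end{pmatrix}.
\]
Let $A^\circ$ be its Schur complement. It is singular if and only if $A(t_*)$ is. It equals the submatrix of $A(t_*)$ outside $D$ plus a matrix determined by the exposed data.

\emph{Step 4: the pairs are sparse.} Let $x$ be a fixed $[0,1]$-valued function on the lines and on the edges of $\sH_0$, with $\sum_vx_v+d^{-1}\sum_ex_e\le s$. Put
\[
y_v:=\mathbf 1_{\{v\text{ flagged}\}}\min\Big(1,\ x_v+\sum_{u:\,uv\in\Gamma\cap\sH_0}(x_u+x_{uv})\Big).
\]
For a flagged line $v$ we have $x_v+x_{v'}+x_{vv'}\le3y_v$. By \eqref{eq:flags}, $\sum_v\E y_v\le5Kn^{-\gamma}s$. The variables $y_v$ are independent as $v$ runs over the rows, and also as $v$ runs over the columns. So for fixed $\epsilon>0$ and large $n$, inequality \eqref{eq:chernoff} gives
\begin{equation}\label{eq:pairs}
\P\Big(\sum_{v\text{ flagged}}(x_v+x_{v'}+x_{vv'})\ge\epsilon s\Big)\le2n^{-\gamma\epsilon s/12}.
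\end{equation}

For a tame set $U$, take $x_v=s_U(v)$, $x_e=\mathbf 1_{\{e\in\partial U\}}$, $s=3w(U)$ and $\epsilon=1/300$. By Lemma \ref{lem:tame}, whp every tame $U$ separates at most $w(U)/100$ pairs, and the edges of $\partial U$ meeting $D$ have weight at most $w(U)/100$. From now on only edges avoiding $D$ are called free. Since $0.48/4-0.01=0.11$, property (c) follows.

Next let $x$ be the indicator of the neighbourhood of a line in $\sH_0$, with $s=d$ and $\epsilon=10^{-3}$. By \eqref{eq:pairs}, whp every line has at most $d/1000$ neighbours in $D$. This gives (b).

\emph{Step 5: the remaining randomness.} A line outside $D$ has at least $K/50$ single groups. By (A1), in at most $2C_0$ of them the edge that has arrived goes to $D$. In at most $2d/(1000g)\le K/400$ of them, more than half of the edges go to $D$. So we can select $2h$ single groups of neither kind, and discard from them the edges meeting $D$.

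Finally, expose the arrival times of all edges other than the free edges and the edges of the selected groups. Nothing has been learned about the free edges. Of a selected group we know only that one of its remaining edges arrives by time $p$ and that the others arrive after time $2p$. As $p\le t_*\le2p$, this proves (a). We have not conditioned on (A1)--(A3); they served only to show that the procedure succeeds whp.
\end{proof}

\section{Robust subgraphs of transitive graphs}\label{app:transitive}

We adapt the classical argument with atoms, due to Mader and Watkins; see \cite[Section 3.3]{GR}.

\begin{proof}[Proof of Lemma \ref{lem:transitive}]
The components of a transitive graph are transitive and isomorphic to each other. So consider a connected transitive graph on a set $V$ of lines, of large degree $d$, which is not $L$-robust. Call $U\subset V$ \emph{large} if $2L\le|U|\le|V|-2L$. Among the large sets minimizing $w$, choose a set $U$ of smallest size. Then $w(U)<L$ and $|U|\le|V|/2$. By \eqref{eq:small-sets}, $|U|>d$.

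Let $U'\ne U$ be the image of $U$ under an automorphism preserving the parts. If $|U\cap U'|\ge2L$, then both $U\cap U'$ and $U\cup U'$ are large. The inequality
\[
w(U\cap U')+w(U\cup U')\le w(U)+w(U')
\]
would then make $U\cap U'$ a smaller minimizer. Hence $|U\cap U'|<2L$.

Every line of $U$ has at least $d/2$ neighbours in $U$, since otherwise removing it would decrease $w$. By \eqref{eq:balance}, $U$ has at least $(d-L)/2$ rows. As $w(U)<L$, one of these rows has at least $3d/4$ neighbours in $U$. This row lies in no other image $U'$, for otherwise $|U\cap U'|\ge d/4$. By transitivity, every row lies in exactly one image of $U$. The same argument applies to the columns.

Thus the images of $U$ partition $V$. Delete all edges between distinct images. The resulting spanning subgraph is again transitive, and hence regular. Its components have at most $|U|\le|V|/2$ lines, and its degree is smaller than $d$ by
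\[
d\,w(U)/|U|<Ld/|U|<L .
\]

Repeat this step as long as the graph is not $L$-robust. Suppose that $m$ steps have been made, starting from degrees $d_1>\dots>d_m\ge L$ and using sets $U_1,\dots,U_m$. Then $|U_i|\ge2^{m-i}d_m$ and $d_i\le(m-i+1)d_m$. The total loss of degree is therefore at most
\[
L\sum_{j\ge0}(j+1)2^{-j}=4L .
\]
In particular the degree stays large enough for the next step. The components shrink at each step, so the process terminates with the required subgraph.
\end{proof}

\end{document}
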